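\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Ex}{{\mathbf E}}
\newcommand{\Rp}{{\mathbb R_+}}
\newcommand{\Hs}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sinc}{sinc}

\begin{document}

\begin{center}{\Large \bf
Dimension and smoothness in unitary representations of diffeomorphism groups
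}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\begin{center}
{\bf Abstract}
\end{center}

\noindent
A unitary representation of the diffeomorphism group of a $d$-dimensional manifold $X$ determines a random closed subset of $X$, its support. We prove that the support of every representation that is continuous in the $C^r$ topology has upper box dimension at most $2(r-1)$. For each $r\ge1$, the value $\min\{d,2(r-1)\}$ is attained by an irreducible representation. For an arbitrary compact set of dimension $D$, we construct a measure on its embeddings into $X$ that is quasi-invariant under $C^r$ diffeomorphisms for all $r>1+D/2$, and we show that no such measure exists for $r<1+D/2$. These results apply to the question of Kondratiev, Lytvynov and Vershik about random measures that are quasi-invariant under both diffeomorphisms and multipliers. Such random measures with a dense set of atoms exist for $r>1+d/2$ and do not exist for $r<1+d/2$.}
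\vspace{2mm}

\section{Introduction}

Unitary representations of a diffeomorphism group are usually built from a random geometric object whose law is quasi-invariant under the group. The object may be a set of points, a curve, a fractal, or a measure spread over the whole manifold. A basic problem of the theory is to decide which objects can occur. We will show that the dimension of the object is limited by the smoothness of the diffeomorphisms, and we will find the exact limit. It holds for all unitary representations, whether or not they are given in terms of a measure.

Let $X$ be a manifold of dimension $d$, and let $\Diff_0(X)$ be the group of its smooth, compactly supported diffeomorphisms. The best known representations of $\Diff_0(X)$ come from locally finite configurations \cite{GGPS,VGG}, and for the Poisson measure one derivative of the diffeomorphism is enough. Ismagilov \cite{Is71,Is72} related a larger class of representations to measures on the space of all closed subsets of $X$. Quasi-invariant laws were found for random Cantor subsets of a half-line by Neretin \cite{Ner}, and for configurations with accumulation points by Goldin, Moschella and Sakuraba \cite{GMS}. The latter paper describes the construction of such laws for spatially extended objects as unsolved in general.

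At the other extreme are the measures of Shavgulidze \cite{Sh78,Sh88} and Khafizov \cite{Kh}. They live on groups of diffeomorphisms of finite smoothness and are quasi-invariant under much smoother diffeomorphisms. Lee and Miller \cite{LM} recently used them to prove several conjectures of Zimmer, and these measures are the sole source of their regularity assumption $r\ge10\lfloor d/4\rfloor+9$. On the circle, the exponent $3/2$ appears in several settings. Examples are Navas' theorem on Kazhdan groups \cite{Navas} and the Cameron--Martin theorem for SLE welding measures \cite{FS,Fan}. These results rest on one particular cocycle or family of measures. We know of no earlier bound, valid for all representations or for all quasi-invariant measures, that relates smoothness to dimension.

Our starting point is the paper of Kondratiev, Lytvynov and Vershik \cite{KLV}. They considered the semidirect product $\mathfrak G$ of $\Diff_0(X)$ and the group of positive multipliers, and asked for laws of random measures that are quasi-invariant under $\mathfrak G$ and admit a Laplace operator. They observed that measure-valued L\'evy processes with a dense set of atoms are never quasi-invariant, and they worked instead with a weaker property, partial quasi-invariance; see also \cite{IL,DS}. This leaves open what is required of the group if a random measure with dense atoms is to be quasi-invariant in the full sense.

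Every continuous unitary representation of $\Diff_0(X)$ has a canonical projection-valued measure on the closed sets $F\subset X$, which we call its support. Our main result, Theorem~\ref{main}, states that continuity of the representation in the $C^r$ topology implies
\begin{equation}\label{bound}
\dim F\le 2(r-1)\quad\text{almost everywhere},
\end{equation}
where $\dim$ is the upper box dimension. In particular, for $r<1+d/2$, every $C^r$-continuous representation is realized over nowhere dense sets of zero volume. For the proof, we show that every such representation has a densely defined Laplace operator, formed from vector fields at all scales. We then show that a vector of finite energy is close to a vector fixed by all diffeomorphisms of a typical small ball.

The bound \eqref{bound} is optimal for every individual compact set $K\subset X$. We construct a random $C^1$ embedding of $K$ whose law is quasi-invariant under $C^r$ diffeomorphisms as soon as $\dim K<2(r-1)$ (Theorem~\ref{embed}). The same construction gives irreducible representations with equality in \eqref{bound} for each $r\in[1,1+d/2]$ (Theorem~\ref{irred}).

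Finally, we return to the group $\mathfrak G$. We find mixtures of gamma measures, and of other L\'evy laws from \cite{KLV}, that have dense atoms, admit a Laplace operator, and are quasi-invariant under all multipliers and all $C^r$ diffeomorphisms with $r>1+d/2$. For smooth diffeomorphisms, quasi-invariant mixtures could also be made from Shavgulidze's measures. What is new here is the exponent $1+d/2$, together with the fact that below it no random measure with dense support is quasi-invariant.

\section{The support of a representation}

\subsection{Groups of diffeomorphisms}

Throughout, $X$ is a connected Riemannian manifold without boundary, compact or not, of dimension $d\ge1$. A {\it chart} is an open subset of $X$ identified with $\R^d$ by a diffeomorphism, and a {\it coordinate ball} is a Euclidean ball in a chart. We write $B(x,R)$ for an open Euclidean ball and put $B_R:=B(0,R)$. The letters $c,C$ denote positive constants that may change from line to line.

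For a compact set $K$, let $\mathcal N_K(\eps)$ be the largest number of points of $K$ whose mutual distances are at least $\eps$. The upper box dimension of $K$ is
$$\dim K:=\limsup_{\eps\to0}\frac{\log\mathcal N_K(\eps)}{\log(1/\eps)}.$$
For a closed set $F$, we let $\dim F$ be the supremum of the dimensions of its compact subsets. This number is not smaller than the Hausdorff dimension.

For real $r\ge1$, let $\Diff^r_0(X)$ be the group of compactly supported $C^r$ diffeomorphisms; for non-integer $r$, $C^r$ is the H\"older class. Convergence of diffeomorphisms, or of vector fields, always includes the requirement that the supports lie in one compact set. We use two standard facts, valid for $1\le s<r$; cf.\ \cite{NR}.
\begin{itemize}
\item[(H1)] Each element of $\Diff_0^r(X)$ is a $C^s$ limit of elements of $\Diff_0(X)$.
\item[(H2)] If $f_n\to f$ and $g_n\to g$ in $\Diff_0^r(X)$, then $f_n^{-1}g_n\to f^{-1}g$ in $C^s$.
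\end{itemize}

For open $U\subset X$, let $\Vect_0(U)$ be the space of smooth vector fields with compact support in $U$. Let $G_U$ be the group of smooth diffeomorphisms joined to the identity by an isotopy with compact support in $U$. Approximating a time-dependent field by piecewise constant ones, we see that each element of $G_U$ is a $C^\infty$ limit of products of time-one maps $\exp v$, $v\in\Vect_0(U)$. By the fragmentation lemma \cite[Chap.~2]{Ban}, if $U=\bigcup_iU_i$, then the groups $G_{U_i}$ generate $G_U$.

\begin{definition}
Let $r\in[1,\infty]$. A unitary representation $\pi$ of $\Diff_0(X)$ in a separable Hilbert space $\Hs$ is {\it $C^r$-continuous} if $\pi(g_n)\to1$ strongly whenever $g_n\to\id$ in $C^r$. For $r=\infty$ we simply call $\pi$ continuous.
\end{definition}

In particular, every strongly continuous representation of $\Diff_0^r(X)$ restricts to a $C^r$-continuous representation of $\Diff_0(X)$.

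\subsection{A spectral measure on closed sets}

Let $\pi$ be continuous. Denote by $\Hs_U$ the subspace of vectors fixed by $G_U$, and by $Q_U$ the orthogonal projection onto it. By fragmentation,
\begin{equation}\label{frag}
\Hs_{\bigcup_i U_i}=\bigcap_i\Hs_{U_i},\qquad\text{and clearly}\quad \pi(g)\Hs_U=\Hs_{g(U)}.
\end{equation}
Let $\F(X)$ be the space of closed subsets of $X$, with the $\sigma$-algebra generated by the sets $\{F\mid F\cap U=\emptyset\}$, $U$ open. The idea of the next theorem belongs to Ismagilov \cite{Is71,Is72}. We include a proof in the generality that we need.

\begin{theorem}\label{support}
There is a unique projection-valued measure $E$ on $\F(X)$ such that
$$E\{F\mid F\cap U=\emptyset\}=Q_U\quad\text{for all open }U\subset X.$$
It satisfies $\pi(g)E(\mathcal A)\pi(g)^{-1}=E(g\mathcal A)$.
\end{theorem}

\begin{proof}
Step 1. We show that $Q_U$ and $Q_V$ commute. By \eqref{frag}, we may assume that $V$ is a coordinate ball. Let $\xi\in\Hs_U$ and $\zeta:=Q_V\xi$. It suffices to prove that $\zeta\in\Hs_U$. The vector $\zeta$ is fixed by $G_V$. It is also fixed by $G_{U\setminus\overline V}$, because this group commutes with $G_V$. So it remains to treat a neighborhood of a point of $U\cap\partial V$.

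Take a chart inside $U$, centered at this point, in which $V$ is given by $y_1<0$. Put $W:=(-1,1)^d$ and $W_t:=W\cap\{y_1<t\}$, $0<t<1$. Let $(f_t)$ be the flow of a compactly supported field that equals the first basis vector $e_1$ on $(-3,3)^d$. Then $f_t(V)\supset W_t$, so $\pi(f_t)\zeta$ is fixed by $G_{W_t}$. Let $\chi\ge0$ be smooth, compactly supported in $\{y_1>0\}$, and equal to $1$ on $[t/2,1]\times[-1,1]^{d-1}$. The map $h:=\exp(-\chi e_1)$ fixes $\zeta$ and sends $W$ into $W_t$. For $g\in G_W$ we have $hgh^{-1}\in G_{W_t}$, and therefore
$$\|\pi(g)\zeta-\zeta\|=\|\pi(hgh^{-1})\zeta-\zeta\|\le2\|\pi(f_t)\zeta-\zeta\|.$$
Letting $t\to0$, we get $\zeta\in\Hs_W$.

Step 2. Let $\mathcal U$ be a countable base of the topology. The commuting projections $Q_B$, $B\in\mathcal U$, have a joint spectral measure on $\{0,1\}^{\mathcal U}$. Let $E$ be its image under the map $q\mapsto X\setminus\bigcup_{B:\,q_B=1}B$. The image of $q$ misses a compact set $L$ exactly when finitely many $B$ with $q_B=1$ cover $L$. Hence, by \eqref{frag}, $E\{F\cap L=\emptyset\}$ is the supremum of the $Q_W$ over open $W\supset L$. Exhaust $U$ by compact sets $L_n\subset\operatorname{int}L_{n+1}$. Then
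$$Q_U\le E\{F\cap L_n=\emptyset\}\le Q_{\operatorname{int}L_n},$$
and letting $n\to\infty$ gives the required formula. The sets $\{F\cap U=\emptyset\}$ are closed under intersection. This gives uniqueness, and uniqueness together with \eqref{frag} gives the last assertion.
\end{proof}

We call $E$ the {\it support} of $\pi$. For a unit vector $\xi$, the measure $E_\xi:=\langle E(\cdot)\xi,\xi\rangle$ is the law of a random closed set.

\subsection{Quasi-regular representations}

If a probability measure $\mu$ on a $\Diff_0(X)$-space is quasi-invariant, its quasi-regular representation in $L^2(\mu)$ is
$$(\pi(g)\xi)(\omega)=\xi(g^{-1}\omega)\,\big(d(g\mu)/d\mu\big)^{1/2}(\omega).$$
We will use three Polish spaces on which $\Diff_0^1(X)$ acts continuously. They are the space $\M(X)$ of Radon measures with the vague topology, where the action is by pushforward; the space $\F_0(X)$ of nonempty compact sets with the Hausdorff metric; and the space $C(K,X)$ of continuous maps from a compact set $K$, where the action is by composition on the left.

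\begin{lemma}\label{ident}
Let $\mu$ be a quasi-invariant probability measure whose quasi-regular representation is continuous.

{\rm(i)} If $\mu$ lives on $\M(X)$, then $E(\mathcal A)$ is the multiplication by $\mathbf 1_{\mathcal A}(\supp\eta)$.

{\rm(ii)} If $\mu$ lives on $\F_0(X)$ and is concentrated on nowhere dense sets, then $E(\mathcal A)$ is the multiplication by $\mathbf 1_{\mathcal A}$.
\end{lemma}

\begin{proof}
Let $\Omega_U$ be the set $\{\eta(U)=0\}$ in case (i) and $\{F\cap U=\emptyset\}$ in case (ii). We must show that $\Hs_U=L^2(\Omega_U,\mu)$. The inclusion $\supset$ holds because $G_U$ fixes each point of $\Omega_U$. Conversely, if $\xi\in\Hs_U$, then the finite measure $\mu':=|\xi|^2\mu$ is $G_U$-invariant. Let $B$ be a coordinate ball with $\overline B\subset U$. Every ball $B'\subset B$ is the image of $B$ under an element of $G_U$.

In case (i), the finite random variables $\eta(B')\le\eta(B)$ have the same distribution under $\mu'$, so they are equal a.e. Taking two disjoint balls $B'$, we get $\eta(B)=0$ a.e. In case (ii), the nested events $\{F\cap B=\emptyset\}\subset\{F\cap B'=\emptyset\}$ have the same measure. A nowhere dense set misses some ball $B'\subset B$ with rational center and radius, so $F\cap B=\emptyset$ a.e. In both cases, countably many balls $B$ cover $U$.
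\end{proof}

\begin{lemma}\label{auto}
If a probability measure on $\M(X)$ is quasi-invariant under $\Diff_0^r(X)$, then its quasi-regular representation is $C^{r'}$-continuous for each $r'>r$.
\end{lemma}

\begin{proof}
Fix a compact set $L$. Consider the diffeomorphisms supported in $L$ that are of class $C^s$ for all $s<r'$, with the topology of convergence in all these classes. By (H1) and (H2), they form a Polish group, and this group acts continuously on $\M(X)$. The Radon--Nikodym derivatives have a jointly Borel version, obtained as a martingale limit along finite partitions. So $\pi$ is a Borel homomorphism from this group to the unitary group. A Borel homomorphism of Polish groups is continuous \cite[Theorem~9.10]{Kechris}.
\end{proof}

\section{Laplace operator}

Fix a chart $\R^d\subset X$. For $v\in\Vect_0(B_1)$, $n\ge0$ and $x\in\R^d$, let
$$v_{n,x}(y):=2^{-n}v\big(2^n(y-x)\big)$$
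be the copy of $v$ in the ball $B(x,2^{-n})$. For a field $v$, let $A(v)$ be the self-adjoint operator with $\pi(\exp tv)=e^{itA(v)}$. We put $\|A(v)\xi\|=\infty$ if $\xi$ is not in its domain. Note that
\begin{equation}\label{gen}
\|\pi(\exp v)\xi-\xi\|\le\|A(v)\xi\|.
\end{equation}

\begin{theorem}\label{laplace}
Let $\pi$ be $C^r$-continuous, let $\beta>2(r-1)$, and let $v^0,v^1,\ldots\in\Vect_0(B_1)$. Then there are weights $w_j>0$ such that the quadratic form
\begin{equation}\label{form}
q(\xi):=\sum_{j,n\ge0}w_j\,2^{n(d-\beta)}\int_{B_2}\|A(v^j_{n,x})\xi\|^2\,dx
\end{equation}
is finite on a dense subspace of $\Hs$.
\end{theorem}

The form $q$ is lower semicontinuous, hence closed. So it defines a self-adjoint operator, which is a sum of squares of generators. As in Nelson's work on Lie groups \cite{Nelson}, we obtain vectors in the form domain by heat regularization. Our heat flow is a random walk version of a Brownian motion in the diffeomorphism group, cf.\ \cite{Bax}.

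\begin{proof}[Proof of Theorem~\ref{laplace}]
Step 1. Let $k:=\lfloor r\rfloor$. Choose $r<s<s'<k+1$ with $2(s'-1)<\beta$, and $p\ge2$ with $(s-r)p>d$. Let $Y$ be the Sobolev--Slobodeckij space $W^{s,p}(B_4,\R^d)$, with norm given by
$$\|u\|_Y^p=\sum_{i\le k}\|D^iu\|_{L^p(B_4)}^p+\int_{B_4}\int_{B_4}\frac{|D^ku(y)-D^ku(z)|^p}{|y-z|^{d+(s-k)p}}\,dy\,dz.$$
We have continuous embeddings $C^{s'}\subset Y\subset C^r$. Since $Y$ is isomorphic to a subspace of an $L^p$ space, martingale differences $\Delta_m$ with values in $Y$ satisfy
\begin{equation}\label{type}
\Ex\Big\|\sum_m\Delta_m\Big\|_Y^2\le C\sum_m\Ex\|\Delta_m\|_Y^2,
\end{equation}
see \cite{Pisier}. Furthermore, if $\phi\in G_{B_4}$ and $\|\phi-\id\|_Y\le1$, then
\begin{equation}\label{comp}
\|u\circ\phi\|_Y\le C\|u\|_{C^{s'}}.
\end{equation}
Indeed, a derivative of $u\circ\phi$ of order at most $k$ is a sum of products of a function $(D^iu)\circ\phi$, $i\le k$, and derivatives of $\phi$ of orders at most $k$. Since $\phi$ is Lipschitz, the first factor has norm at most $C\|u\|_{C^{s'}}$ in $C^{s'-k}\subset W^{s-k,p}$. The other factors are bounded in $W^{s-k,p}$, and this space is an algebra because $(s-k)p>d$.

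Step 2. Fix $j,n$ and $\alpha\in(0,1]$. Let $Z$ be the intersection of $B_2$ with a uniformly random translate of the lattice $2^{1-n}\mathbb Z^d$. Let $t_x$, $x\in Z$, be independent and uniform on $[-1,1]$, and put
$$h^{j,n}:=\prod_{x\in Z}\exp(\alpha t_xv^j_{n,x}).$$
The factors have disjoint supports, contained in $B_3$. In $C^{k+1}$, the function $\exp(\alpha t_xv^j)-\id$ is $O(\alpha)$, and its mean over $t_x$ is $O(\alpha^2)$. By scaling, there are constants $C_j\ge1$ such that
\begin{equation}\label{step}
\|h^{j,n}-\id\|_{C^{s'}}\le C_j\,\alpha\,2^{n(s'-1)},\qquad
\|\Ex(h^{j,n}-\id)\|_{C^{s'}}\le C_j\,\alpha^2\,2^{n(s'-1)}.
\end{equation}

The operators $A(v^j_{n,x})$, $x\in Z$, commute strongly. So, with $\sinc a:=a^{-1}\sin a$,
$$\Ex\,\pi(h^{j,n})=\Ex\prod_{x\in Z}\sinc\big(\alpha A(v^j_{n,x})\big),$$
which is a self-adjoint contraction. Let $\ell\in\N$, $n\le\ell$, and let $\alpha$ be so small, depending on $\ell$, that always $\alpha^2\ell^2|Z|\le1$. Since $|\sinc a|\le\exp(-c\min\{a^2,1\})$, we have for real numbers $a_x$
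$$1-\prod_{x\in Z}\sinc(\alpha a_x)\ge c\,\alpha^2\sum_{x\in Z}\min\{a_x^2,\ell^2\}.$$
By the spectral theorem and averaging over the lattice,
\begin{equation}\label{lower}
1-\Ex\,\pi(h^{j,n})\ge c\,\alpha^2\,2^{nd}\int_{B_2}\min\{A(v^j_{n,x})^2,\ell^2\}\,dx,
\end{equation}
where $c$ depends only on $d$.

Step 3. Choose $w_j>0$ with $\sum_{j,n}w_jC_j^2\,2^{n(2(s'-1)-\beta)}\le\frac12$. Let the random diffeomorphism $h$ equal $h^{j,n}$ with probability $w_j2^{-n\beta}$, for $j,n\le\ell$, and let $h=\id$ otherwise. The last case has probability at least $\frac12$, so $T:=\Ex\,\pi(h)$ satisfies $0\le T\le1$. Let $q_\ell$ be the form obtained from \eqref{form} by keeping only $j,n\le\ell$ and replacing each $A$ by $\min\{|A|,\ell\}$. The forms $q_\ell$ are bounded and increase to $q$. By \eqref{step} and \eqref{lower},
\begin{equation}\label{three}
\Ex\|h-\id\|_{C^{s'}}^2\le\alpha^2,\quad\|\Ex(h-\id)\|_{C^{s'}}\le\alpha^2,\quad
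\langle(1-T)\zeta,\zeta\rangle\ge c\,\alpha^2q_\ell(\zeta).
\end{equation}

Let $t\in(0,1]$ and $\alpha^2=t/M$, with $M\in\N$ large. Let $h_1,h_2,\ldots$ be independent copies of $h$, and put $\phi_0:=\id$ and $\phi_m:=h_m\circ\phi_{m-1}$. Let $\tau$ be the first $m$ with $\|\phi_m-\id\|_Y>1$. Then
$$\phi_{M\wedge\tau}-\id=\sum_{m=1}^M\mathbf 1_{\{\tau\ge m\}}(h_m-\id)\circ\phi_{m-1}.$$
By \eqref{comp} and \eqref{three}, each term has conditional mean of $Y$-norm at most $C\alpha^2$ and second moment at most $C\alpha^2$. By \eqref{type}, $\Ex\|\phi_{M\wedge\tau}-\id\|_Y^2\le C(t+t^2)$. Hence
\begin{equation}\label{tight}
\mathbf P\big(\|\phi_M-\id\|_Y>\delta\big)\le Ct\delta^{-2},\quad 0<\delta\le1,
\end{equation}
with $C$ independent of $t$, $\ell$ and $M$.

Step 4. Let $\xi\in\Hs$ and $\eps>0$. We have $\Ex\,\pi(\phi_M)=T^M$. By \eqref{tight} and the $C^r$-continuity of $\pi$, we can choose $t$, independent of $\ell$ and $M$, so that $\|T^M\xi-\xi\|\le\eps$. For each $\ell$, take $M$ large enough for Step~2 and put $\zeta_\ell:=T^M\xi$. Since $(1-a)a^{2M}\le1/M$ on $[0,1]$, \eqref{three} gives
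$$q_\ell(\zeta_\ell)\le\frac{\|\xi\|^2}{c\,\alpha^2M}=\frac{\|\xi\|^2}{ct}.$$
Let $\zeta$ be a weak limit of a subsequence of $(\zeta_\ell)$. Then $\|\zeta-\xi\|\le\eps$. The forms $q_\ell$ are increasing and weakly lower semicontinuous, so $q_\ell(\zeta)\le\|\xi\|^2/(ct)$ for all $\ell$. Thus $q(\zeta)<\infty$.
\end{proof}

\section{Dimension of the support}

We can now prove the main result. Step~2 of the proof is a variant of Mautner's lemma \cite{Mautner}, in which one contracting element is replaced by a sequence of contractions at smaller and smaller scales.

\begin{theorem}\label{main}
Let $r\ge1$, and let $\pi$ be a $C^r$-continuous unitary representation of $\Diff_0(X)$ with support $E$. Then $\dim F\le2(r-1)$ for $E$-almost all $F\in\F(X)$.
\end{theorem}

\begin{proof}
Step 1. We may assume that $2(r-1)<d$. Fix $2(r-1)<\beta<\beta'<d$. The unit balls of countably many charts cover $X$, and $\dim$ is stable under finite unions. So it suffices to show, in one chart, that $\dim(F\cap\overline{B_1})\le\beta'$ a.e.

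Let $v^0\in\Vect_0(B_1)$ be equal to $-(\log2)y$ on $B_{1/2}$. Let $v^1,v^2,\ldots\in\Vect_0(B_{1/2})$ be such that every element of $\Vect_0(B_{1/2})$ is a $C^\infty$ limit of fields from this list. Take the form $q$ from Theorem~\ref{laplace} and a vector $\xi$ with $q(\xi)<\infty$. Then
\begin{equation}\label{decay}
\int_{B_2}\|A(v^j_{m,x})\xi\|^2\,dx\le w_j^{-1}q(\xi)\,2^{-m(d-\beta)},\quad j,m\ge0.
\end{equation}
In particular, for a.e.\ $x\in B_2$, we have $\sum_m\|A(v^j_{m,x})\xi\|<\infty$ for all $j$.

Step 2. Fix such an $x$ and $n\ge0$. We claim that
\begin{equation}\label{mautner}
\|\xi-Q_{B(x,2^{-n-1})}\xi\|\le\sum_{m\ge n}\|A(v^0_{m,x})\xi\|.
\end{equation}
The diffeomorphism $f_m:=\exp v^0_{m,x}$ acts on $B(x,2^{-m-1})$ as the homothety with center $x$ and ratio $\frac12$. Hence
\begin{equation}\label{conj}
f_m\,\exp(v^j_{m,x})\,f_m^{-1}=\exp(v^j_{m+1,x}),\quad j\ge1.
\end{equation}
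Put $\xi_n:=\xi$ and $\xi_m:=\pi(f_n^{-1}\cdots f_{m-1}^{-1})\xi$ for $m>n$. By \eqref{gen},
$$\|\xi_{m+1}-\xi_m\|=\|\pi(f_m^{-1})\xi-\xi\|\le\|A(v^0_{m,x})\xi\|.$$
So $\xi_m$ converges to a vector $\xi_\infty$, whose distance from $\xi$ is at most the right-hand side of \eqref{mautner}. By \eqref{conj} and \eqref{gen}, for $j\ge1$,
$$\|\pi(\exp v^j_{n,x})\xi_m-\xi_m\|=\|\pi(\exp v^j_{m,x})\xi-\xi\|\to0\quad\text{as }m\to\infty.$$
Thus $\xi_\infty$ is fixed by all $\exp v^j_{n,x}$, $j\ge1$. By continuity, it is fixed by $\exp v$ for all $v\in\Vect_0(B(x,2^{-n-1}))$, and so $\xi_\infty\in\Hs_{B(x,2^{-n-1})}$. This proves \eqref{mautner}.

Step 3. Let $V_n(F)$ be the Lebesgue measure of the set of those $x\in B_2$ for which $B(x,2^{-n-1})$ meets $F$. By Theorem~\ref{support}, \eqref{mautner}, \eqref{decay} and Minkowski's inequality,
\begin{align*}
\int V_n(F)\,dE_\xi(F)&=\int_{B_2}\|\xi-Q_{B(x,2^{-n-1})}\xi\|^2\,dx\\
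&\le C\Big(\sum_{m\ge n}2^{-m(d-\beta)/2}\Big)^2\le C\,2^{-n(d-\beta)}.
\end{align*}
Hence $\sum_n2^{n(d-\beta')}V_n(F)<\infty$ for $E_\xi$-a.a.\ $F$. The vectors $\xi$ are dense in $\Hs$, so this holds for $E$-a.a.\ $F$. Since $\mathcal N_{F\cap\overline{B_1}}(2^{-n})\le C2^{nd}V_n(F)$, we get $\dim(F\cap\overline{B_1})\le\beta'$.
\end{proof}

\begin{corollary}\label{local}
Let $\pi$ be $C^r$-continuous with $r<1+d/2$, and let $x\in X$. Then the union of the spaces $\Hs_U$ over the neighborhoods $U$ of $x$ is dense in $\Hs$.
\end{corollary}

\begin{proof}
Almost every $F$ has zero volume. By Fubini's theorem, applied to a scalar measure equivalent to $E$, we have $E\{F\mid x\in F\}=0$ for some $x$. Since $\Diff_0(X)$ is transitive on $X$, this holds for all $x$. Therefore $Q_U\uparrow1$ as $U$ shrinks to $x$.
\end{proof}

\begin{corollary}\label{randmeas}
Let a probability measure $\mu$ on $\M(X)$ be quasi-invariant under $\Diff_0^r(X)$. Then $\dim\supp\eta\le2(r-1)$ for $\mu$-a.a.\ $\eta$.
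\end{corollary}

\begin{proof}
Combine Lemma~\ref{auto}, Lemma~\ref{ident}(i) and Theorem~\ref{main}, and let $r'\downarrow r$.
\end{proof}

\begin{remark}
The contractions $f_m$ are essential. The gamma random measure has full support, yet its law is invariant under all volume-preserving homeomorphisms.
\end{remark}

\section{Quasi-invariant measures}

\subsection{A random diffeomorphism}\label{model}

Fix a nonempty compact set $K\subset\R^N$ and an integer $k\ge1$. We will randomize the $k$-jets of a diffeomorphism at the points of finer and finer nets in $K$. Level-by-level randomization goes back to Dubins and Freedman \cite{DF}, and successive conditional densities are used for quasi-invariance in \cite{GMS}. We join the jets as in Whitney's extension theorem \cite{Whitney}, and we compare measures by Kakutani's method \cite{Kak}.

Let $\rho>0$ be sufficiently small, depending on $N$ and $k$. Put
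$$\eps_0:=1,\qquad\eps_n:=\rho^n\eps_{n-1},\qquad\tau_n:=\rho^{nk}.$$
Let $\emptyset=\Lambda_0\subset\Lambda_1\subset\Lambda_2\subset\cdots$, where $\Lambda_n$ is a maximal $\eps_n$-separated subset of $K$ for $n\ge1$. A point of $\Lambda_n\setminus\Lambda_{n-1}$ is said to have {\it level} $n$.

Choose smooth functions $\chi_{n,x}\ge0$, $x\in\Lambda_n$, supported in $B(x,3\eps_n)$, with the following properties. Their sum is at most $1$, and it equals $1$ on the $\eps_n$-neighborhood of $K$. The function $\chi_{n,x}$ equals $1$ near $x$. Finally, $|D^i\chi_{n,x}|\le C(N,i)\eps_n^{-i}$ for all $i$. For example, start from the usual partition of unity $\tilde\chi_x$ for these balls and from bump functions $b_x$, supported in $B(x,\eps_n/2)$ and equal to $1$ near $x$, and take $\chi_{n,x}:=b_x+(1-\sum_zb_z)\tilde\chi_x$.

Let $\mathcal P$ be the space of polynomial maps $\R^N\to\R^N$ of degree at most $k$, with the Euclidean norm of the coefficients. Consider families $a=(a_x)$ of elements of $\mathcal P$, indexed by $\bigcup_n\Lambda_n$, with $|a_x|\le3\tau_n$ for $x$ of level $n$. Define
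\begin{equation}\label{hn}
h_n(y):=y+\eps_n\sum_{x\in\Lambda_n\setminus\Lambda_{n-1}}\chi_{n,x}(y)\,a_x\Big(\frac{y-x}{\eps_n}\Big),\qquad\Phi_n:=h_1\circ\dots\circ h_n.
\end{equation}
With $C$ depending only on $N$ and $k$,
\begin{equation}\label{hbound}
|D^i(h_n-\id)|\le C\tau_n\eps_n^{1-i},\quad0\le i\le k+2.
\end{equation}
So $h_n$ is a diffeomorphism. It equals the identity near $\Lambda_{n-1}$.

By \eqref{hbound}, $|D\Phi_n-1|\le C\rho$ and $\|D^2\Phi_n\|_\infty\le2\|D^2\Phi_{n-1}\|_\infty+C\tau_n\eps_n^{-1}$. By induction $\|D^2\Phi_n\|_\infty\le\eps_n^{-1}$, and hence $\|\Phi_n-\Phi_{n-1}\|_{C^1}\le C\tau_n$. Thus $\Phi_n$ converges in $C^1$ to a diffeomorphism $\Phi$. It satisfies $\|\Phi-\id\|_{C^1}\le C\rho$ and equals the identity outside the $3\rho$-neighborhood of $K$. In the same way, we define
$$\Psi_m:=\lim_{n\to\infty}h_{m+1}\circ\dots\circ h_n,\quad\text{so that}\quad\Phi=\Psi_0=\Phi_m\circ\Psi_m.$$

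Fix a smooth function $\varphi\ge0$ on $\mathcal P$ that is positive exactly on the open unit ball and has $\int\varphi^2=1$. Put $\varphi_n(a):=\tau_n^{-\dim\mathcal P/2}\varphi(a/\tau_n)$. We now let the $a_x$ be independent, with density $\varphi_n^2$ at level $n$. We denote by $\nu_m$ the law of $\Psi_m|_K$ in $C(K,\R^N)$. The norm of a measure will be its total variation.

\begin{theorem}\label{key}
Let $k<r\le k+1$, and assume that
\begin{equation}\label{entropy}
\mathcal N_K(\eps)\le C\eps^{-2(r-1)}\exp\big(-c|\log\eps|^{2/3}\big),\quad0<\eps<1.
\end{equation}
Then, for each $m\ge0$, there is a constant $C_m$ such that
$$\|g\nu_m-\nu_m\|\le C_m\|g-\id\|_{C^r}$$
for every $g\in\Diff_0(\R^N)$ that has the $k$-jet of the identity at all points of $\Lambda_m$.
\end{theorem}

Note that \eqref{entropy} holds whenever $\dim K<2(r-1)$, and that for $m=0$ there is no condition on $g$.

\begin{proof}[Proof of Theorem~\ref{key}]
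We may assume that $\|g-\id\|_{C^r}$ is small. Let $[u]_{r,B}$ be the H\"older seminorm of order $r-k$ of $D^ku$ on a ball $B$. Let $T_xu$ be the Taylor polynomial of degree $k$ of $u$ at $x$. We put
$$u^{y,n}(z):=\eps_n^{-1}u(y+\eps_nz).$$
Thus the map $\id+u$ becomes $\id+u^{y,n}$ in the coordinate $z$.

Step 1. Fix a family $a$ with $|a_x|\le2\tau_n$ at each level $n>m$. We will construct a family $a'$ with $|a'_x|\le3\tau_n$ and smooth diffeomorphisms $g_m=g,\,g_{m+1},\ldots$ such that $g_n$ has the $k$-jet of the identity on $\Lambda_n$ and
\begin{equation}\label{swap}
g_{n-1}\circ h_n=h_n'\circ g_n.
\end{equation}
Here $h_n'$ is defined by \eqref{hn} with $a'$ in place of $a$. Put
$$\delta_n:=\sup_{y\in K}\|(g_n-\id)^{y,n}\|_{C^r(B_1)},\qquad\kappa_n:=\rho^{-n}\tau_n^{-1}\delta_{n-1}.$$

Assume that $g_{n-1}$ has been constructed and that $\kappa_n$ is below a small constant that does not depend on $n$. Let $u:=g_{n-1}-\id$. We have $u^{y,n}(z)=\rho^{-n}u^{y,n-1}(\rho^nz)$. So, for $y\in K$, the following bounds hold on $B_5$:
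\begin{equation}\label{ubound}
|u^{y,n}|\le\rho^{-n}\delta_{n-1},\quad\max_{1\le i\le k}|D^iu^{y,n}|\le\delta_{n-1},\quad[u^{y,n}]_{r,B_5}\le\rho^{n(r-1)}\delta_{n-1}.
\end{equation}
Let $w:=u\circ h_n$, so that $g_{n-1}\circ h_n=h_n+w$, and define
$$h_n':=h_n+\sum_{x\in\Lambda_n}\chi_{n,x}T_xw.$$
For $x\in\Lambda_{n-1}$ we have $T_xw=T_xu=0$. Hence $h_n'$ has the form \eqref{hn}, with
\begin{equation}\label{Sx}
a_x'=S_x(a_x):=a_x+T_0\big(u^{x,n}\circ(\id+a_x)\big).
\end{equation}
By \eqref{ubound},
\begin{equation}\label{shift}
|S_x(a_x)-a_x|\le C\rho^{-n}\delta_{n-1}=C\kappa_n\tau_n\le\tau_n.
\end{equation}
So $h_n'$ is a diffeomorphism, and \eqref{swap} defines $g_n$. The maps $h_n'$ and $g_{n-1}\circ h_n$ have the same $k$-jets on $\Lambda_n$. Therefore $g_n$ has the $k$-jet of the identity there.

Step 2. We claim that
\begin{equation}\label{contract}
\delta_n\le C\rho^{n(r-1)}\delta_{n-1}.
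\end{equation}
Fix $y\in K$. In this step we write all maps in the coordinate $z$ and omit the superscripts. By \eqref{hbound}, $h_n-\id$ and $h_n'-\id$ have $C^{k+2}$ norm at most $C\tau_n$, and $h_n(B_4)\subset B_5$.

By the chain rule, $D^kw$ is the sum of $((D^ku)\circ h_n)(Dh_n)^{\otimes k}$ and of terms $((D^iu)\circ h_n)P_i$, $1\le i<k$. Each $P_i$ is a sum of products of derivatives of $h_n$ in which at least one factor has order $\ge2$. So $\|P_i\|_{C^1}\le C\tau_n$. Also, $(Dh_n)^{\otimes k}$ has Lipschitz constant at most $C\tau_n$. Since $\tau_n\le\rho^{n(r-1)}$, \eqref{ubound} gives
$$[w]_{r,B_4}\le C\big(\rho^{n(r-1)}+\tau_n\big)\delta_{n-1}\le C\rho^{n(r-1)}\delta_{n-1}.$$
On $B_1$ the functions $\chi_{n,x}$ sum to $1$, so there
$$e:=g_{n-1}\circ h_n-h_n'=\sum_x\chi_{n,x}(w-T_xw).$$
The number of nonzero terms is bounded, and their points $x$ lie in $B_4$. By Taylor's formula, $\|e\|_{C^r(B_1)}\le C[w]_{r,B_4}$. Finally,
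$$g_n-\id=\Big(\int_0^1\big(D(h_n')^{-1}\big)\circ(h_n'+te)\,dt\Big)e.$$
The integral is bounded in $C^r(B_1)$, because $D(h_n')^{-1}$ is bounded in $C^{k+1}$ and $h_n'+te$ is bounded in $C^r(B_1)$. This proves \eqref{contract}.

We have $\delta_m\le C_m\|g-\id\|_{C^r}$. Iterating \eqref{contract}, we find a constant $b$ such that
$$\kappa_n\le\bar\kappa_n:=C_m\,b^n\eps_n^{r-1}\|g-\id\|_{C^r}.$$
Since $|\log\eps_n|\ge cn^2$, \eqref{entropy} gives
\begin{equation}\label{sum}
\sum_{n>m}|\Lambda_n|\,\bar\kappa_n^2\le C_m\|g-\id\|_{C^r}^2\sum_nb^{2n}e^{-cn^{4/3}}\le C_m\|g-\id\|_{C^r}^2.
\end{equation}
In particular, all $\bar\kappa_n$ are as small as Step~1 requires, and the construction goes on for all $n$.

By \eqref{swap}, $g\circ h_{m+1}\circ\dots\circ h_n=h'_{m+1}\circ\dots\circ h_n'$ on $\Lambda_n$. The union of the sets $\Lambda_n$ is dense in $K$. Therefore
\begin{equation}\label{inter}
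g\circ\Psi_m(a)=\Psi_m(a')\quad\text{on }K.
\end{equation}

Step 3. Let $x$ have level $n$. The map $S_x$ in \eqref{Sx} is defined on the ball of radius $2\tau_n$ in $\mathcal P$. It depends, smoothly, only on the coefficients of levels below $n$. Write $a_x=a^0+\dots+a^k$ as a sum of homogeneous parts. The constant part of $S_x(a_x)$ is $a^0+u^{x,n}(a^0)$. For $i\ge1$, its part of degree $i$ is $(1+Du^{x,n}(a^0))a^i$ plus a function of $a^0,\dots,a^{i-1}$. By \eqref{ubound}, $S_x$ is therefore injective, and its Jacobian satisfies
$$J_x=\det\big(1+Du^{x,n}(a^0)\big)^{\dim\mathcal P/N},\qquad|J_x-1|\le C\bar\kappa_n.$$
By \eqref{shift} and Brouwer's fixed point theorem, the image of $S_x$ contains the ball of radius $\tau_n$. So both $\varphi_n$ and $J_x^{1/2}\varphi_n\circ S_x$ are unit vectors in $L^2$ of the ball of radius $2\tau_n$. By \eqref{shift}, their distance is at most $C\bar\kappa_n$. Hence
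\begin{equation}\label{affinity}
\int\varphi_n\cdot(\varphi_n\circ S_x)\,J_x^{1/2}\,da_x\ge1-C\bar\kappa_n^2.
\end{equation}

Now keep only the levels $m+1,\dots,M$. Let $p$ and $p'$ be the joint densities of $a$ and $a'$. The map $a\mapsto a'$ is triangular with respect to the levels, so it is injective and has Jacobian $\prod_xJ_x$. Thus
$$\int\sqrt{pp'}=\int\prod_x\varphi_{n(x)}(a_x)\,\varphi_{n(x)}(S_x(a_x))\,J_x^{1/2}\,da,$$
where $n(x)$ is the level of $x$. We integrate level by level, starting with the highest, and use \eqref{affinity}. This gives $\int\sqrt{pp'}\ge1-C\sum_n|\Lambda_n|\bar\kappa_n^2$. By \eqref{sum},
$$\|p-p'\|_{L^1}\le2\|\sqrt p-\sqrt{p'}\|_{L^2}\le C_m\|g-\id\|_{C^r},$$
uniformly in $M$. So the same bound holds for the laws of the infinite families $a$ and $a'$. The theorem now follows from \eqref{inter}.
\end{proof}

\begin{lemma}\label{zeroone}
Let the assumptions of Theorem~\ref{key} hold. Let $\mathcal A\subset C(K,\R^N)$ be a Borel set with $\nu_0(\mathcal A\triangle g\mathcal A)=0$ for all $g\in\Diff_0(\R^N)$. Then $\nu_0(\mathcal A)\in\{0,1\}$.
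\end{lemma}

\begin{proof}
Fix $m$. The law of the family $z$ of coefficients of levels at most $m$ is equivalent to the Lebesgue measure on an open set $O$. The conditional probability of $\mathcal A$ given $z$ is
$$P(z):=\nu_m\big(\Phi_m(z)^{-1}\mathcal A\big).$$
By martingale convergence, it suffices to show that $P$ is a.e.\ constant for each $m$.

Let $\mathcal J(z)$ be the family of $k$-jets of $\Phi_m(z)$ at the points of $\Lambda_m$. At a point $x$ of level $n$, this is the jet of $\Phi_{n-1}\circ h_n$. It depends only on $z_x$ and the lower levels, and for fixed lower levels it is a local diffeomorphism in $z_x$. Hence $\mathcal J$ is a local diffeomorphism from $O$ to the manifold of families of jets.

Let $a,b\in O$ be points of approximate continuity of $P$, and put $g:=\Phi_m(b)\Phi_m(a)^{-1}$. Composition with $g$ is a diffeomorphism of the manifold of jets. So there is a diffeomorphism $R$ from a neighborhood of $a$ onto a neighborhood of $b$ such that $R(a)=b$ and $\mathcal J(R(z))=g\mathcal J(z)$. The map
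$$f_z:=\Phi_m(R(z))^{-1}\,g\,\Phi_m(z)$$
has the $k$-jet of the identity on $\Lambda_m$, and $f_z\to\id$ in $C^\infty$ as $z\to a$. By the invariance of $\mathcal A$, for a.e.\ $z$ near $a$,
$$P(z)=\nu_m\big((g\Phi_m(z))^{-1}\mathcal A\big)=(f_z\nu_m)\big(\Phi_m(R(z))^{-1}\mathcal A\big).$$
By Theorem~\ref{key}, the right-hand side is $P(R(z))+o(1)$ as $z\to a$. Diffeomorphisms preserve density points, so $P(a)=P(b)$.
\end{proof}

\subsection{Random embeddings}

Let us call a probability measure $\nu$ on $\M(X)$, $\F_0(X)$ or $C(K,X)$ {\it $C^r$-stable} if $\|g_n\nu-\nu\|\to0$ whenever $g_n\in\Diff_0(X)$ and $g_n\to\id$ in $C^r$. Fix a sequence $(\psi_j)$ in $\Diff_0(X)$ that contains the identity and is such that every element of $\Diff_0(X)$ is a $C^\infty$ limit of its terms. For any numbers $c_j>0$ with sum $1$, put
\begin{equation}\label{average}
\bar\nu:=\sum_jc_j\,\psi_j\nu.
\end{equation}

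\begin{lemma}\label{aver}
Let $\nu$ be $C^r$-stable. Then $\bar\nu$ is quasi-invariant under $\Diff_0^{r'}(X)$ for each $r'>r$, and its quasi-regular representation of $\Diff_0(X)$ is $C^r$-continuous.
\end{lemma}

\begin{proof}
Let $g\in\Diff_0^{r'}(X)$ and $r<s<r'$. By (H1), there are terms $f_n$ of the sequence $(\psi_j)$ with $f_n\to g$ in $C^s$. By (H2), $f_n^{-1}f_m\to\id$ in $C^r$ as $n,m\to\infty$. So $(f_n\nu)$ is a Cauchy sequence in total variation. Its weak limit is $g\nu$, and hence $g\nu\ll\bar\nu$. Applying this to each $g\psi_j$, we get $g\bar\nu\ll\bar\nu$.

Each $\psi_j\nu$ is $C^r$-stable, and hence so is $\bar\nu$. For a bounded continuous function $\xi$,
$$\|\pi(g)\xi-\xi\|\le\|\xi\|_\infty\|g\bar\nu-\bar\nu\|^{1/2}+\|\xi\circ g^{-1}-\xi\|_{L^2(\bar\nu)}.$$
This tends to zero as $g\to\id$ in $C^r$, and such functions $\xi$ are dense.
\end{proof}

For a compact set $K\subset X$, let $\Emb(K)\subset C(K,X)$ be the set of restrictions to $K$ of elements of $\Diff_0^1(X)$.

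\begin{theorem}\label{embed}
Let $K\subset X$ be a nonempty compact set, and put $r_K:=1+\frac12\dim K$.

{\rm(i)} There is a probability measure on $\Emb(K)$ that is quasi-invariant under $\Diff_0^r(X)$ for every $r>r_K$. If $K$ lies in a chart, this measure can be chosen ergodic under $\Diff_0(X)$.

{\rm(ii)} For $1\le r<r_K$, no probability measure on $\Emb(K)$ is quasi-invariant under $\Diff_0^r(X)$.
\end{theorem}

\begin{proof}
(i) Take $k:=\lfloor r_K\rfloor$. Then \eqref{entropy} holds for all $r\in(r_K,k+1]$.

First let $K$ lie in a chart. We use subsec.~\ref{model} with $N=d$ and regard $\nu_0$ as a measure on $\Emb(K)$. The sets $\Phi(K)$ lie in a fixed compact subset $L$ of the chart. Let $\chi$ be a cutoff function equal to $1$ on $L$. If $g\in\Diff_0(X)$ tends to the identity in $C^r$, then so does $\id+\chi\cdot(g-\id)\in\Diff_0(\R^d)$, and the two maps agree on $L$. By Theorem~\ref{key}, $\nu_0$ is $C^r$-stable. By Lemma~\ref{aver}, $\bar\nu_0$ has the required quasi-invariance. Let a Borel set $\mathcal A$ be invariant modulo $\bar\nu_0$. Then $(\psi_j\nu_0)(\mathcal A)=\nu_0(\mathcal A)$ for all $j$, and this number is $0$ or $1$ by Lemma~\ref{zeroone}. So $\bar\nu_0$ is ergodic.

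In the general case, embed $X$ as a closed submanifold of some $\R^N$. This does not change $\dim K$. Let $\Pi$ be the nearest point projection from a tubular neighborhood onto $X$, and let $P_x$ be the orthogonal projection onto the normal space at $x\in X$. For small $\rho$, the map $\Pi\circ\Phi|_X$ is $C^1$-close to the identity and equals it outside a fixed compact set. So it belongs to $\Diff_0^1(X)$. Let $\nu$ be the law of $\Pi\circ\Phi|_K$. For $g\in\Diff_0(X)$ near the identity, the map
$$\hat g(y):=g(\Pi y)+P_{g(\Pi y)}(y-\Pi y)$$
satisfies $\Pi\circ\hat g=g\circ\Pi$ on a fixed neighborhood of $K$. It tends to the identity in $C^r$ there when $g$ does. Cutting off $\hat g$ as above and using Theorem~\ref{key}, we see that $\nu$ is $C^r$-stable. It remains to apply Lemma~\ref{aver}.

(ii) Fix a finite measure $\eta_K$ with support $K$. The map $f\mapsto f\eta_K$ from $\Emb(K)$ to $\M(X)$ is equivariant. Since $f$ is bi-Lipschitz, $\dim\supp f\eta_K=\dim K$. So Corollary~\ref{randmeas} applies.
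\end{proof}

\begin{example}
For a compact $p$-dimensional submanifold the critical exponent is $1+p/2$, whatever the dimension of $X$. It is $3/2$ for loops and $2$ for surfaces. The box dimension is never smaller than the topological one, so in this case statement (ii) extends to all continuous injective maps. In particular, let $X$ be compact and $K=X$. Then $\Diff^1(X)$ carries a probability measure that is left quasi-invariant under $\Diff^r(X)$ for all $r>1+d/2$. For $r<1+d/2$, not even the homeomorphism group carries such a measure.
\end{example}

\subsection{Irreducible representations}

\begin{theorem}\label{irred}
For each $r\ge1$, there is an irreducible $C^r$-continuous unitary representation of $\Diff_0(X)$ whose support is concentrated on sets of dimension exactly $\min\{d,2(r-1)\}$. If $r\le1+d/2$, this representation is not $C^s$-continuous for any $s\in[1,r)$.
\end{theorem}

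\begin{proof}
We may assume that $r\le1+d/2$. Let $r>1$ and $D:=2(r-1)$. Choose a set $I\subset\N$ with $|I\cap[1,m]|=mD/d-m^{2/3}+O(1)$. In a chart, put
$$K:=\Big\{\sum_{m\in I}2^{-m}e_m\ \Big|\ e_m\in\{0,1\}^d\Big\}.$$
Then $\mathcal N_K(2^{-m})$ is comparable to $2^{Dm-dm^{2/3}}$. So $\dim K=D$ and \eqref{entropy} holds. Moreover, $K$ has zero volume and hence is nowhere dense.

Take the integer $k$ with $k<r\le k+1$. As in the proof of Theorem~\ref{embed}, $\nu_0$ is $C^r$-stable and $\bar\nu_0$ is ergodic. Let $\mu$ be the image of $\bar\nu_0$ under the equivariant map $f\mapsto f(K)\in\F_0(X)$. Then $\mu$ is ergodic and is concentrated on nowhere dense sets of dimension $D$. By Lemma~\ref{aver}, applied to the image of $\nu_0$, the measure $\mu$ is quasi-invariant and its quasi-regular representation $\pi$ is $C^r$-continuous. For $r=1$, the law $\mu$ of a single random point with a smooth positive density has all these properties.

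An operator that commutes with $\pi$ commutes with all $Q_U$, and hence with $E$. By Lemma~\ref{ident}(ii), it commutes with $L^\infty(\mu)$, so it is the multiplication by a function. This function is invariant, and therefore constant. Thus $\pi$ is irreducible. The statement about the support follows from Lemma~\ref{ident}(ii), and the last statement follows from Theorem~\ref{main}.
\end{proof}

\section{The cone of Radon measures}

\subsection{Quasi-invariance with respect to $\mathfrak G$}

We recall the setting of \cite{KLV}. The cone $\K(X)\subset\M(X)$ consists of the purely atomic measures $\eta=\sum_xs_x\delta_x$. A multiplier is a positive continuous function $\theta$ equal to $1$ outside a compact set; it acts by $\eta\mapsto\theta\eta$. Let $\mathfrak G^r$ be the semidirect product of $\Diff^r_0(X)$ and the group of multipliers. The group $\mathfrak G$ of \cite{KLV} is contained in every $\mathfrak G^r$.

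Let $d\lambda(s)=l(s)s^{-1}\,ds$ on $\Rp=(0,\infty)$, where $l$ is continuous and positive. We assume that $\lambda(\Rp)=\infty$, that $\int\min\{1,s\}\,d\lambda(s)<\infty$, and that
\begin{equation}\label{levy}
\sup_{t\in[1/n,\,n]}\int_{\Rp}|l(ts)-l(s)|\,s^{-1}\,ds<\infty,\quad n\in\N.
\end{equation}
The gamma measure corresponds to $l(s)=e^{-s}$, for which the integral in \eqref{levy} equals $|\log t|$. For a non-atomic $\sigma\in\M(X)$, let $\mu_{\lambda,\sigma}$ be the law of $\sum_is_i\delta_{x_i}$, where $\{(s_i,x_i)\}$ is a Poisson process on $\Rp\times X$ with intensity $\lambda\otimes\sigma$. The laws studied in \cite{KLV} are those for which $\sigma$ is the Riemannian volume.

\begin{theorem}\label{cone}
{\rm(i)} There is a probability measure $\mathsf P$ on $\M(X)$, concentrated on measures with a continuous positive density and having a locally finite mean, with the following property. For every $\lambda$ as above, the probability measure
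\begin{equation}\label{mix}
\mu:=\int\mu_{\lambda,\sigma}\,d\mathsf P(\sigma)
\end{equation}
on $\K(X)$ is quasi-invariant under $\mathfrak G^r$ for all $r>1+d/2$. For $\mu$-a.a.\ $\eta$, the atoms of $\eta$ are dense in $X$.

{\rm(ii)} Let $1\le r<1+d/2$. Every $\mathfrak G^r$-quasi-invariant probability measure on $\M(X)$ is concentrated on measures whose support is nowhere dense and has zero volume.
\end{theorem}

\begin{proof}
Statement (ii) follows from Corollary~\ref{randmeas}. To prove (i), take a locally finite family of charts whose unit balls cover $X$. In the $i$-th chart, let $\Phi^{(i)}$ be the random diffeomorphism of subsec.~\ref{model} for $K=\overline{B_2}$ and $k=\lfloor1+d/2\rfloor$. We take these diffeomorphisms independent, with $\rho$ so small that $\Phi^{(i)}(B_2)\supset B_1$. Let $\sigma_i$ be the measure $\max\{0,2-|y|\}\,dy$ in the $i$-th chart. Then
$$\sigma:=\sum_i\Phi^{(i)}\sigma_i$$
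has a continuous positive density and a locally finite mean.

A diffeomorphism supported in a given compact set affects only finitely many of the independent maps $\Phi^{(i)}|_K$. So, as in the proof of Theorem~\ref{embed}, the law of $\sigma$ is $C^r$-stable for all $r>1+d/2$. Let $\mathsf P$ be its average \eqref{average}, with weights $c_j$ that decrease so fast that the mean stays locally finite. By Lemma~\ref{aver}, $\mathsf P$ is quasi-invariant under $\Diff^r_0(X)$ for all $r>1+d/2$.

Let $\mu(\mathcal A)=0$, so that $\mu_{\lambda,\sigma}(\mathcal A)=0$ for $\mathsf P$-a.a.\ $\sigma$. For $g\in\Diff_0^r(X)$ we have $g\mu_{\lambda,\sigma}=\mu_{\lambda,g\sigma}$. Hence
$$(g\mu)(\mathcal A)=\int\mu_{\lambda,\sigma}(\mathcal A)\,d(g\mathsf P)(\sigma)=0.$$
For a multiplier $\theta$ we argue as in \cite[Theorem~4]{KLV}. The law $\theta\mu_{\lambda,\sigma}$ comes from the Poisson process with intensity $l(s/\theta(x))s^{-1}\,ds\,d\sigma(x)$. This intensity is equivalent to $\lambda\otimes\sigma$, and by \eqref{levy} their difference has finite total variation. Two such Poisson processes have equivalent laws \cite{Sko}. So $(\theta\mu)(\mathcal A)=0$.

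Finally, the atoms are dense because $(\lambda\otimes\sigma)(\Rp\times U)=\infty$ for every nonempty open set $U$.
\end{proof}

Thus $\mathfrak G$ has a quasi-regular representation in $L^2(\K(X),\mu)$. By Lemmas~\ref{ident} and~\ref{auto}, its restriction to $\Diff_0(X)$ is $C^r$-continuous for all $r>1+d/2$ and has $\Hs_U=\{0\}$ for every nonempty $U$. So the exponent in Corollary~\ref{local} cannot be increased.

The Laplace operator of \cite{KLV} can also be defined for the measure \eqref{mix}. Let $\mathcal{FC}$ be the dense subspace of $L^2(\K(X),\mu)$ formed by the functions
$$F(\eta)=f\Big(\sum_x\varphi_1(s_x,x),\dots,\sum_x\varphi_n(s_x,x)\Big),$$
where $f\in C_b^\infty(\R^n)$, $\varphi_i\in C_0^\infty(\Rp\times X)$, and $x$ runs over the atoms of $\eta$. Let $(\nabla^\K F)(\eta,x)$ be the pair consisting of the gradient of $F$ in the position of the atom $x$ and the derivative of $F$ in $\log s_x$.

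\begin{theorem}
For the measure \eqref{mix}, the form
$$\mathcal E(F):=\frac12\int\sum_x|(\nabla^\K F)(\eta,x)|^2\,d\mu(\eta),\quad F\in\mathcal{FC},$$
is well defined and closable in $L^2(\K(X),\mu)$. Hence its closure has a self-adjoint generator.
\end{theorem}

\begin{proof}
By the Mecke formula \cite{Mecke}, for measurable $H\ge0$,
$$\int\sum_xH(\eta,x)\,d\mu(\eta)=\int d\mathsf P(\sigma)\int d\mu_{\lambda,\sigma}(\eta)\int H(\eta+s\delta_x,x)\,d\lambda(s)\,d\sigma(x).$$
Since $\mathsf P$ has a locally finite mean, this shows that $\mathcal E(F)<\infty$.

Let $F_n\to0$ in $L^2(\mu)$, and let $\nabla^\K F_n$ converge to a field $V$ in the norm defined by $\mathcal E$. We must show that $V=0$. Pass to a subsequence along which $F_n\to0$ a.e.\ and the squared norms of $\nabla^\K F_n-V$ are summable. By the formula above, the following holds for a.a.\ $(\sigma,\eta)$. The smooth functions $f_n(s,x):=F_n(\eta+s\delta_x)$, with $(s,x)$ treated as an additional atom, tend to zero Lebesgue-a.e. Their gradients converge in $L^2_{\rm loc}$, because the density of $\lambda\otimes\sigma$ is locally bounded away from zero. By the Poincar\'e inequality, $f_n\to0$ in $H^1_{\rm loc}$. So the limit of the gradients vanishes, and $V=0$. Applied to a constant sequence, this argument also shows that $\mathcal E$ is well defined on $\mu$-classes.
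\end{proof}

\subsection{An open problem: the critical exponent}

Theorem~\ref{cone} does not cover the value $r=1+d/2$. At this value, Theorem~\ref{irred} gives a representation whose support has dimension $d$, but this support has zero volume. We do not know whether a $C^{1+d/2}$-continuous representation can have a support with interior points. Both of our methods stop short of this case. The random walk in Theorem~\ref{laplace} needs slightly more smoothness than the representation does, and the series \eqref{sum} diverges when $K$ is a ball. On a surface, the question is whether a random measure with dense support can be quasi-invariant under all compactly supported $C^2$ diffeomorphisms.

\end{document}
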